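\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\frakb}{\mathfrak{b}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
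\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[A Sublinear Bound for Pluricanonical Maps]{A Sublinear Bound for Pluricanonical Maps of Varieties with Large Fundamental Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an $n$-dimensional projective manifold of general type. Koll\'ar showed that $|mK_X|$ is birational for $m\geq 10^n$ when the algebraic fundamental group of $X$ is generically large, and Chen-Hacon suggested that a quadratic bound should hold.

We prove that $m\geq 32\,n^{2/3}$ suffices, assuming only that the topological fundamental group is generically large. For every big line bundle $L$ on a manifold with generically large fundamental group, we also prove that $|m(K_X+L)|$ is birational for $m\geq 64\,n^{2/3}$. The proof combines $L^2$ extension of jets on the universal cover, a tensor power estimate for von Neumann dimensions, and a way of cutting log canonical centers whose cost depends on the codimension gained.
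\end{abstract}

\subjclass[2020]{14E05, 14C20, 14F35, 32J25, 32Q30}

\maketitle

{\small\tableofcontents}

\section{Introduction}

A variety of general type is determined birationally by its pluricanonical forms, and one would like to know which weight is enough. By Hacon-McKernan \cite{HM}, Takayama \cite{Ta06} and Tsuji \cite{Ts}, this weight can be bounded in terms of the dimension $n$. The bound grows at least linearly, even if $K_X$ is ample: on a double cover of $\mathbb{P}^n$ branched along a smooth hypersurface of degree $2n+4$, the system $|mK_X|$ is birational only for $m\geq n+2$.

A large fundamental group gives an additional source of sections. Following Koll\'ar \cite{Ko93,Ko95}, a projective manifold $X$ has \textbf{generically large fundamental group} if the image of $\pi_1(Z^\nu)\to\pi_1(X)$ is infinite for every positive dimensional subvariety $Z$ through a very general point, where $Z^\nu$ is the normalization. Asking for an infinite image in the algebraic fundamental group is a stronger condition. Under that condition, one has the following result.

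\begin{theorem}[Koll\'ar \cite{Ko95}] \label{Thm:Kollar}
Let $X$ be an $n$-dimensional projective manifold of general type with generically large algebraic fundamental group. Then $|mK_X|$ defines a birational map for $m\geq10^n$.
\end{theorem}

Chen-Hacon \cite[Introduction]{CH} remarked that, in view of Angehrn-Siu \cite{AS}, a quadratic bound is to be expected. This article is concerned with the resulting problem:
\begin{quotation}
\itshape Can the bound $10^n$ in Theorem \ref{Thm:Kollar} be lowered to a quadratic one, or further? Does such a bound hold when only the topological fundamental group is generically large, so that finite covers are not available?
\end{quotation}

Some related results are known. For varieties of general type and maximal Albanese dimension, Chen-Hacon \cite{CH} obtained the bound $5n+1$, and Jiang-Lahoz-Tirabassi \cite{JLT} proved that $|3K_X|$ is birational. These proofs use the Albanese map. For a generically large topological fundamental group, Takayama \cite{Ta01} proved non-vanishing theorems for adjoint bundles. With no assumption on the fundamental group, Han \cite[Theorem 1.3]{Han} recently obtained a linear bound for normal varieties whose canonical divisor is Cartier, nef and big.

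Our main result answers both questions, with a bound that is less than linear.

\begin{theorem} \label{MainThm:Can}
Let $X$ be a complex projective manifold of general type and dimension $n\geq1$, with generically large fundamental group. Then $|mK_X|$ defines a birational map for every integer
\begin{equation*}
m\geq 32\,n^{2/3}.
\end{equation*}
\end{theorem}

Here, $K_X$ need not be nef, the Cartier index of the canonical model is arbitrary, and $\pi_1(X)$ need not be residually finite. The theorem applies, for instance, to every compact manifold covered by a bounded domain in $\CC^n$. We do not know of an earlier sublinear bound even for this class. There is also a version for adjoint bundles.

\begin{theorem} \label{MainThm:Adj}
Let $X$ be a complex projective manifold of dimension $n\geq1$ with generically large fundamental group, and let $L$ be a big line bundle on $X$. Then $|m(K_X+L)|$ defines a birational map for every integer $m\geq64\,n^{2/3}$.
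\end{theorem}

We do not claim that the exponent $2/3$ is optimal. In particular, whether there is a bound independent of $n$ is not decided here.\\

The proof follows the strategy of \cite{AS,HM,Ta06,Ts}, in which log canonical centers are cut down until a point is reached. Cutting one dimension at a time is too expensive for our purpose, and we use the following statement instead. A subvariety has \emph{cost at most $\tau$} if it is a log canonical center of an effective $\QQ$-divisor $D\sim_\QQ\tau'H$ with $\tau'\leq\tau$ (see Definition \ref{Def:Cost}).

\begin{theorem} \label{MainThm:Cut}
Let $H$ be an ample $\QQ$-Cartier divisor on a normal projective variety $Y$. Let $W\subset Y$ be a subvariety of dimension $r\geq1$ and cost at most $\tau$. Suppose $0<c_1\leq\cdots\leq c_r$ are real numbers such that
\begin{equation} \label{Eq:CutCond}
c_1c_2\cdots c_r\,(H^r\cdot W)>r^r.
\end{equation}
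Then for general $x\in W$, there exist $j\in\{1,\ldots,r\}$ and a subvariety $Z\subset W$ through $x$ of dimension $r-j$ and cost at most $\tau+c_j$.
\end{theorem}

For $c_1=\cdots=c_r$, this is the usual cutting step at a general point. The point of the theorem is that a small drop in dimension is charged a small cost.

The fundamental group enters through a volume inequality (Theorem \ref{Thm:Volume}). It yields two lower bounds for the degree of a center $W$ of dimension $r$ and cost at most $\tau$ through a very general point of the canonical model:
\begin{equation*}
H^r\cdot W\geq\frac{r!}{(\tau+3)^r} \quad\text{and}\quad H^r\cdot W\geq\frac{1}{2^r}.
\end{equation*}
The first bound lets us cut without increasing $(\tau+3)r^2$. The second lets us pass from dimension $r$ to a point at an additional cost of $2er$. Switching between them at $r\approx n^{2/3}$ gives the exponent in Theorem \ref{MainThm:Can}. Poincar\'e series then convert isolated centers at single points into the separation of two points.\\

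Section \ref{Sec:Pre} fixes notation and states the results that we quote. Section \ref{Sec:Volume} contains the volume inequality, and Section \ref{Sec:Cut} contains the proof of Theorem \ref{MainThm:Cut}. Theorems \ref{MainThm:Can} and \ref{MainThm:Adj} are proved in Section \ref{Sec:Main}.

\section{Preliminaries} \label{Sec:Pre}

We work over $\CC$, subvarieties are irreducible, and $\NN=\{0,1,2,\ldots\}$. A countable union of proper subvarieties is called a \textbf{thin} set. For singularities of pairs and the negativity lemma, we refer to \cite{KM}.

Let $X$ be a projective manifold of dimension $n\geq1$, let $\pi:\tX\to X$ be its universal cover, and let $\Gamma$ be the deck group. We pull back a K\"ahler form $\omega$, line bundles and smooth Hermitian metrics from $X$ to $\tX$ without changing notation. For a line bundle $N$ on $X$, let $\calH(N)$ be the Hilbert space of $L^2$ holomorphic sections of $N$ on $\tX$.

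By the mean value inequality and Cauchy's estimates, each $f\in\calH(N)$ tends to zero at infinity, and its jets of any fixed order are square summable along each fibre of $\pi$, with a bound in terms of $\|f\|$. Hence $\calH(N)\cdot\calH(N')\subset\calH(N+N')$, and the jets of such a product are summable along each fibre.

Given an orthonormal basis $\{f_i\}$ of $\calH(N)$, the \textbf{Bergman kernel} $B_N=\sum_i|f_i|^2$ is a smooth $\Gamma$-invariant function. The \textbf{von Neumann dimension} of $\calH(N)$ is
\begin{equation*}
h_{(2)}(N):=\int_\Omega B_N\,dV_\omega,
\end{equation*}
where $\Omega$ is a fundamental domain. It is positive if $\calH(N)\neq0$. If there is an injective bounded $\Gamma$-equivariant map $\calH(N)\to\calH(N')$, then $h_{(2)}(N)\leq h_{(2)}(N')$. The $L^2$ index theorem and the $L^2$ Kawamata-Viehweg vanishing theorem give the following formula.

\begin{theorem}[see \cite{At,Ko95,CD}] \label{Thm:Index}
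If $L$ is a nef and big line bundle on $X$, then $h_{(2)}(K_X+L)=\chi(X,K_X+L)$.
\end{theorem}

Sections will be constructed by extending them from small open sets.

\begin{lemma} \label{Lemma:Ext}
Let $L$ be a line bundle on $X$ with a smooth metric $h_0$. Let $h$ be a singular metric on $L$ over $\tX$ such that $h\geq\eps h_0$ and $\sqrt{-1}\Theta(L,h)\geq\eps\omega$ for some $\eps>0$. Let $S\subset\tX$ be a finite set, and assume that the multiplier ideal $\calI(h)$ is trivial on a punctured neighborhood of each $p\in S$. Given holomorphic germs $f_p$ of $K_X+L$ at the points $p\in S$, there exists $F\in\calH(K_X+L)$ with $F-f_p\in\calI(h)_p$ for $p\in S$ and $F\in\calI(h)_q$ for $q\notin S$.
\end{lemma}

\begin{proof}
Put $f=\sum_p\chi_pf_p$, where $\chi_p$ is a cut-off function with small support that equals $1$ near $p$. Then $\bar\pd f$ is $L^2$ with respect to $h$. Since $(\tX,\omega)$ is complete K\"ahler, Demailly's $L^2$ existence theorem \cite[Th\'eor\`eme 5.1]{De} gives a solution of $\bar\pd u=\bar\pd f$ that is $L^2$ with respect to $h$, hence also with respect to $h_0$. Take $F=f-u$.
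\end{proof}

Suppose that $X$ has generically large fundamental group, and let $\Sigma_X$ be a thin set outside of which the defining condition holds. Then $\Gamma$ is infinite, and no positive dimensional compact subvariety of $\tX$ meets $\pi^{-1}(X\setminus\Sigma_X)$. If $W\not\subset\Sigma_X$ is a positive dimensional subvariety, then every resolution of $W$ also has generically large fundamental group. Indeed, a birational morphism of normal projective varieties is surjective on fundamental groups.

We shall use Kawamata's subadjunction \cite{Ka} in the following form.

\begin{theorem}[{see \cite[Theorem 1.2]{FH}}] \label{Thm:Subadj}
Let $Y$ be a normal projective variety and let $\Delta\geq0$ be a $\QQ$-divisor such that $K_Y+\Delta$ is $\QQ$-Cartier. Suppose that $(Y,\Delta)$ is lc at the generic point of a subvariety $W$, and that $W$ is an lc center. Let $\nu:W^\nu\to Y$ be the map from the normalization of $W$. Then
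\begin{equation*}
\nu^*(K_Y+\Delta)\sim_\QQ K_{W^\nu}+B+J,
\end{equation*}
where $B\geq0$ and $J$ is the push-forward of a nef $\QQ$-divisor on a projective resolution of $W^\nu$.
\end{theorem}

\section{A Volume Inequality from the Universal Cover} \label{Sec:Volume}

In this section, $X$ is a projective manifold of dimension $n\geq1$ with generically large fundamental group.

\subsection{\texorpdfstring{$L^2$}{L2} Extension of Jets} \hfill

Results of the following kind are due to Takayama \cite{Ta01} and Eyssidieux \cite{Ey}. We include a short proof of the version that we need.

\begin{proposition} \label{Prop:Jets}
Let $L$ be a big line bundle on $X$. There is a thin set $\Sigma_L\subset X$ such that, for every finite set $S\subset\pi^{-1}(X\setminus\Sigma_L)$ and every $j\in\NN$, the elements of $\calH(K_X+L)$ realize arbitrary $j$-jets on $S$.
\end{proposition}

\begin{proof}
Let $A_0$ be very ample and put $G=K_X+(n+1)A_0$. Given $p\in\tX$, let $\{\ell_i\}$ be a basis of the sections of $A_0$ vanishing at $\pi(p)$. Applying Lemma \ref{Lemma:Ext} with the weight $(\sum|\ell_i|^2)^{-n}$, we find an element of $\calH(G)$ that is nonzero at $p$. By $\Gamma$-invariance, $B_G$ lies between two positive constants.

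Write $L\sim_\QQ A+E$ with $A$ ample and $E\geq0$, and put $\Sigma_L=\Sigma_X\cup\supp E$. For $k\geq1$, let $\calV\subset\calH(G)$ be the subspace of sections vanishing to order at least $k$ on $S$. It has finite codimension. On its common zero set, $B_G$ equals the finite sum $\sum|f_i|^2$ over an orthonormal basis of $\calV^\perp$. This sum tends to zero at infinity, so the zero set is compact. Therefore the points of $S$ are isolated in it.

Let $\psi=\log\sum|g_i|^2$, where $\{g_i\}$ is an orthonormal basis of $\calV$. Then $\psi$ is bounded above, and $\sqrt{-1}\pd\bar\pd\psi\geq-C\omega$ with $C$ independent of $k$. Moreover, $\psi\leq2k\log|z|+O(1)$ in coordinates centered at any point of $S$. Let $h_A$ be a positively curved metric on $A$ and let $h_E$ be the singular metric defined by $E$. For $k\gg1$, the metric $h=h_Ah_Ee^{-(n+j)\psi/k}$ satisfies the hypotheses of Lemma \ref{Lemma:Ext}, and $\calI(h)_p\subset\frakm_p^{j+1}$ for $p\in S$.
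\end{proof}

\subsection{A Tensor Power Estimate} \hfill

We count leading terms of sections at many points at once, as for multipoint Okounkov bodies \cite{Tr}. As $\Gamma$ may have no proper subgroup of finite index, the set of points is chosen at random, and we use the mass transport principle \cite{BLPS}.

\begin{proposition} \label{Prop:Power}
Let $N$ be a line bundle on $X$ such that $\calH(N)$ realizes all jets of all orders at some point $o\in\tX$. Then for every integer $a\geq1$,
\begin{equation*}
h_{(2)}((a+2)N)\geq a^n\,h_{(2)}(N).
\end{equation*}
\end{proposition}

\begin{proof}
Choose coordinates centered at $\pi(o)$ and a local frame of $N$, and lift them to the points $\gamma o$, $\gamma\in\Gamma$. Let $\prec$ be the graded lexicographic order on $\NN^n$, and let $u^+$ be the successor of $u$. For a nonzero section $f$, let $\nu_\gamma(f)$ be the smallest exponent in its Taylor series at $\gamma o$. Then $\nu_\gamma(fg)=\nu_\gamma(f)+\nu_\gamma(g)$. Put $Q=\{0,\ldots,a-1\}^n$ and $j=n(a-1)$.

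\smallskip
{\itshape\underline{Step 1.}} We interpolate on sparse subsets of the orbit. For each $|u|\leq j$, choose a product $g_u$ of two elements of $\calH(N)$ whose $j$-jet at $o$ is $z^u$. Let $J_\gamma g$ be the vector of Taylor coefficients of $g$ of order at most $j$ at $\gamma o$. There is a finite set $F=F^{-1}\subset\Gamma\setminus\{1\}$ such that
\begin{equation*}
\sum_{\gamma\notin F\cup\{1\}}\|J_\gamma g_u\|_{\ell^1}\leq\tfrac12 \quad\text{for all } |u|\leq j.
\end{equation*}
Call $\Pi\subset\Gamma$ \emph{sparse} if $\beta^{-1}\gamma\notin F$ for all $\beta,\gamma\in\Pi$. For sparse $\Pi$, the operator
\begin{equation*}
(c_{\beta,u})\longmapsto\Big(J_\gamma\sum\nolimits_{\beta,u}c_{\beta,u}\,\beta\cdot g_u\Big)_{\gamma\in\Pi}
\end{equation*}
on $\ell^1(\Pi\times\{|u|\leq j\})$ is within $\frac12$ of the identity, because $J_\gamma(\beta\cdot g)=J_{\beta^{-1}\gamma}g$. Hence it is invertible. In particular, if $\Pi$ is sparse and $1\in\Pi$, then for each $q\in Q$ there exists $g\in\calH(2N)$ with
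\begin{equation} \label{Eq:Peak}
\nu_1(g)=q \quad\text{and}\quad \nu_\gamma(g)\succ q \ \text{ for all } \gamma\in\Pi\setminus\{1\}.
\end{equation}

{\itshape\underline{Step 2.}} Let $(\xi_\gamma)_{\gamma\in\Gamma}$ be independent random variables, uniform on $[0,1]$, and put
\begin{equation*}
\Pi=\{\gamma\in\Gamma:\xi_\gamma<\xi_{\gamma\beta}\text{ for all }\beta\in F\}.
\end{equation*}
This set is sparse, and its law is invariant under left translations. Since $\Gamma$ is infinite, it is almost surely nonempty.

Fix $k\geq1$. Let $\calV_u\subset\calH(kN)$ be the closed subspace of sections whose Taylor coefficients with exponent $\prec u$ vanish at $\gamma o$ for every $\gamma\in\Pi$. Taking the coefficients of $z^u$ at these points defines a bounded map $T_u:\calV_u\to\ell^2(\Pi)\subset\ell^2(\Gamma)$ with kernel $\calV_{u^+}$. Let $R_u$ be the closure of its image. Let $p_k(u)\in[0,1]$ be the squared norm of the orthogonal projection of the basis vector $\delta_1$ onto $R_u$. We claim that
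\begin{equation} \label{Eq:Transport}
h_{(2)}(kN)=\sum\nolimits_{u\in\NN^n}\EE\,p_k(u).
\end{equation}

The polar decomposition of $T_u$ gives a unitary map $U_u:\calV_u\ominus\calV_{u^+}\to R_u$. We regard it as an isometry into $\ell^2(\Gamma)$. These operators depend measurably on $\Pi$, being iterated strong limits of operators that depend on $\Pi$ through its intersection with a finite set. Define
\begin{equation*}
m_u(\gamma,\beta)=\int_{\gamma\Omega}|U_u^*\delta_\beta|^2dV_\omega.
\end{equation*}
Then $\sum_\gamma m_u(\gamma,1)=p_k(u)$, while $\sum_\beta m_u(1,\beta)$ is the integral over $\Omega$ of the Bergman kernel of $\calV_u\ominus\calV_{u^+}$. The construction is equivariant, so $\EE\,m_u(1,\beta)=\EE\,m_u(\beta^{-1},1)$. Thus the two sums have the same expectation. If $\Pi\neq\emptyset$, then $\bigcap_u\calV_u=0$ and $\calH(kN)=\bigoplus_u(\calV_u\ominus\calV_{u^+})$. Summing over $u$ gives \eqref{Eq:Transport}.

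\smallskip
{\itshape\underline{Step 3.}} Fix $\Pi$ and suppose that $p_1(u)>0$. Then $1\in\Pi$, and there exists $f\in\calH(N)$ with $\nu_1(f)=u$ and $\nu_\gamma(f)\succeq u$ for all $\gamma\in\Pi$. For $q\in Q$, take $g$ as in \eqref{Eq:Peak}. The section $f^ag\in\calH((a+2)N)$ satisfies
\begin{equation*}
\nu_1(f^ag)=au+q \quad\text{and}\quad \nu_\gamma(f^ag)\succ au+q \ \text{ for all } \gamma\in\Pi\setminus\{1\}.
\end{equation*}
So $T_{au+q}(f^ag)$ is a nonzero multiple of $\delta_1$, and $p_{a+2}(au+q)=1$. Since $(u,q)\mapsto au+q$ is injective on $\NN^n\times Q$,
\begin{equation*}
\sum\nolimits_vp_{a+2}(v)\geq a^n\,\#\{u:p_1(u)>0\}\geq a^n\sum\nolimits_up_1(u).
\end{equation*}
Taking expectations and using \eqref{Eq:Transport}, we obtain the proposition.
\end{proof}

\subsection{The Volume of the Moving Part} \hfill

The next theorem is an analogue of the Clifford-Severi inequalities of Barja \cite{Ba} and Zhang \cite{Zh} for varieties of maximal Albanese dimension. It will matter that $M$ is a line bundle, and not merely a $\QQ$-divisor.

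\begin{theorem} \label{Thm:Volume}
Let $L$ be a big line bundle on $X$. There exist a projective manifold $X'$, a birational morphism $\mu:X'\to X$, a nef line bundle $M$ and an effective divisor $F$ on $X'$ such that $\mu^*(K_X+L)\sim M+F$ and
\begin{equation*}
\vol(K_X+L)\geq M^n\geq n!\,h_{(2)}(K_X+L)>0.
\end{equation*}
If $L$ is nef and big, then $\vol(K_X+L)\geq n!$.
\end{theorem}

\begin{proof}
Put $N=K_X+L$. By Proposition \ref{Prop:Jets}, $\calH(N)\neq0$. The ideal sheaf generated by $\calH(N)$ is coherent and $\Gamma$-invariant, so it descends to $X$. Let $\mu:X'\to X$ be a resolution on which it becomes $\calO(-F)$, and put $M=\mu^*N-F$. The universal cover of $X'$ is $X'\times_X\tX$.

Let $s_F$ be the section defining $F$. Over a small open subset of $X$, the map $f\mapsto\mu^*f/s_F$ is continuous on the Fr\'echet space of sections lying in the above ideal, by the closed graph theorem. Summing the resulting local estimates over $\Gamma$, we get an injective bounded equivariant map $\calH(N)\to\calH(M)$. Hence $h_{(2)}(M)\geq h_{(2)}(N)$.

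The image of this map has no common zeros. So $B_M>0$ defines a smooth semi-positive metric on $M$, and $M$ is nef. By Proposition \ref{Prop:Jets}, the image also realizes all jets at some point. Choose an ample line bundle $A$ such that $K_{X'}+A$ has a nonzero section. Proposition \ref{Prop:Power}, multiplication by this section, and Theorem \ref{Thm:Index} give
\begin{align*}
a^nh_{(2)}(M)\leq h_{(2)}((a+2)M)&\leq\chi(X',K_{X'}+A+(a+2)M)\\
&=\frac{M^n}{n!}a^n+O(a^{n-1}).
\end{align*}
Letting $a\to+\infty$ proves the first assertion. If $L$ is nef and big, then the positive number $h_{(2)}(N)$ is an integer by Theorem \ref{Thm:Index}.
\end{proof}

\section{Cutting Log Canonical Centers at General Points} \label{Sec:Cut}

In this section, $H$ is an ample $\QQ$-Cartier divisor on a normal projective variety $Y$. The fundamental group plays no role.

\begin{definition} \label{Def:Cost}
Let $W\subsetneq Y$ be a subvariety that meets the smooth locus. We say that $W$ has \textbf{cost at most $\tau$} if there is an effective $\QQ$-divisor $D\sim_\QQ\tau'H$, with $\tau'\leq\tau$, such that $(Y,D)$ is lc at the generic point of $W$ and $W$ is an lc center of $(Y,D)$. By convention, $Y$ has cost $0$, with $D=0$.
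\end{definition}

We first bound the dimension of a linear system by the vanishing orders at which its base locus grows. These orders are finite level versions of the successive minima of Ambro-Ito \cite{AI} and Fulger-Lozovanu \cite{FL}. Polytopal upper bounds of this kind for infinitesimal Newton-Okounkov bodies appear in \cite{FL}. Differentiation with respect to the point is used as in \cite{EKL}.

\begin{lemma} \label{Lemma:Count}
Let $V$ be a finite dimensional space of sections of a line bundle on an $r$-dimensional variety $W$, and let $x\in W$ be a general point. Let $V(t)\subset V$ consist of the sections vanishing to order at least $t$ at $x$. Suppose that $e_1,\ldots,e_r\in\NN$ and that, for each $j$, the common zero set of $V(e_j+1)$ has dimension at least $r-j+1$ at $x$. Then
\begin{equation*}
\dim V\leq\#\{u\in\NN^r:u_j+\cdots+u_r\leq e_j\text{ for }1\leq j\leq r\}.
\end{equation*}
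\end{lemma}

\begin{proof}
We take $x$ to be a smooth point at which all jet evaluation maps on $V$ have maximal rank, and we fix local coordinates and a frame. Let $I_t$ be the space of degree $t$ Taylor terms of the elements of $V(t)$. Then $\sum_t\dim I_t=\dim V$.

By the choice of $x$, every $s\in V(t)$ belongs to a holomorphic family $s_y\in V$ with $s_x=s$ and $s_y(z)=\sum_{|\alpha|\geq t}c_\alpha(y)(z-y)^\alpha$. Differentiating in $y_i$ at $y=x$ shows that $\pd_iI_t\subset I_{t-1}$. Let $J_t\subset\CC[\pd_1,\ldots,\pd_r]_t$ be the annihilator of $I_t$. It follows that $J=\bigoplus J_t$ is an ideal of colength $\dim V$.

Let $C_j$ be the tangent cone at $x$ of the zero set of $V(e_j+1)$. The forms in $I_{e_j+1}$ vanish on $C_j$, so
\begin{equation*}
(v_1\pd_1+\cdots+v_r\pd_r)^{e_j+1}\in J \quad\text{for all } v\in C_j.
\end{equation*}
After a general linear change of coordinates, each $C_j$ projects onto the space of the last $r-j+1$ coordinates. Powers of linear forms span the forms of any given degree. Hence every monomial of degree $e_j+1$ in $\pd_j,\ldots,\pd_r$ is congruent modulo $J$ to a form of the same degree in the ideal $(\pd_1,\ldots,\pd_{j-1})$.

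Consequently, if $u_j+\cdots+u_r>e_j$, then $\pd^u$ is congruent modulo $J$ to a combination of monomials of the same degree with lexicographically larger exponents. By descending induction in each degree, the monomials that satisfy all $r$ inequalities span $\CC[\pd]/J$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{MainThm:Cut}]
Decreasing the $c_i$ slightly, we may assume that they are rational. Put $c_0=0$ and $w_i=c_i-c_{i-1}\geq0$. Let $D$ be as in Definition \ref{Def:Cost}.

\smallskip
{\itshape\underline{Step 1.}} Take $k$ large and divisible, so that $kH$ is very ample, $\calI_W(kH)$ is globally generated, and $H^0(Y,kH)\to V:=H^0(W,kH)$ is surjective. By \eqref{Eq:CutCond}, we may also assume that
\begin{equation} \label{Eq:Many}
\dim V>\frac{(rk+c_1+\cdots+c_r)^r}{r!\,c_1\cdots c_r}\geq\#\Big\{u\in\NN^r:\sum\nolimits_ic_iu_i\leq rk\Big\}.
\end{equation}
The second inequality follows by attaching a unit cube to each lattice point.

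Let $x\in W$ be general. In particular, $Y$ and $W$ are smooth at $x$, and $(Y,D)$ is lc near $x$. Let $e_i\geq1$ be the largest $t$ such that the zero set of $V(t)$ has dimension at most $r-i$ at $x$. Every $u$ counted in Lemma \ref{Lemma:Count} satisfies
\begin{equation*}
\sum\nolimits_ic_iu_i=\sum\nolimits_iw_i(u_i+\cdots+u_r)\leq\sum\nolimits_iw_ie_i.
\end{equation*}
Comparing the lemma with \eqref{Eq:Many}, we obtain
\begin{equation} \label{Eq:Order}
\sum\nolimits_iw_ie_i>rk.
\end{equation}

{\itshape\underline{Step 2.}} Let $\Lambda_i\subset H^0(Y,kH)$ be the preimage of $V(e_i)$, and let $\frakb_i$ be its base ideal. The zero set of $\frakb_i$ lies in $W$ and has dimension at most $r-i$ at $x$. We claim that the triple $(Y,D,\prod_i\frakb_i^{w_i/k})$ is not lc at $x$.

If $W=Y$, this follows from \eqref{Eq:Order} by blowing up $x$. Otherwise, take a log resolution of $(Y,D)$ over the smooth locus of $Y$, carrying a divisor $E$ with center $W$ and log discrepancy $0$. As $x$ is general, there is a point $y\in E$ over $x$ at which $E\to W$ is a submersion, and which lies on no other component of the exceptional locus or of the transform of $D$.

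Let $t_1,\ldots,t_r\in\frakm_x$ restrict to coordinates on $W$, and let $z$ be an equation of $E$ at $y$. Then $z,t_1,\ldots,t_r$ are part of a coordinate system at $y$. Consider the monomial valuation $v$ with $v(z)=\max_ie_i$ and $v(t_1)=\cdots=v(t_r)=1$. It has center $x$, and its log discrepancy with respect to $(Y,D)$ is $r$. Since $\frakb_i\subset\calI_W+(t_1,\ldots,t_r)^{e_i}$ near $x$, we have $v(\frakb_i)\geq e_i$. The claim now follows from \eqref{Eq:Order}.

\smallskip
{\itshape\underline{Step 3.}} Let $\lambda\in[0,1)$ be the largest number for which $(Y,D,\prod_i\frakb_i^{\lambda w_i/k})$ is lc at $x$. It is rational. It is computed by a divisor $E'$ of log discrepancy $0$ for this triple, whose center $Z$ contains $x$ and which satisfies $\ord_{E'}\frakb_i>0$ for some $i$. Thus $Z\subsetneq W$. Write $\dim Z=r-j$.

For $i>j$, the zero set of $\frakb_i$ has dimension less than $r-j$ at $x$, so $\frakb_i$ is trivial at the generic point of $Z$. We may therefore discard these ideals. For $i\leq j$, let $G_i$ be the average of sufficiently many general divisors from $\Lambda_i$, and put
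\begin{equation*}
D'=D+\frac{\lambda}{k}\sum\nolimits_{i\leq j}w_iG_i.
\end{equation*}
By Bertini's theorem on a log resolution, $(Y,D')$ is lc at the generic point of $Z$, and $E'$ is an lc place of it. Since $D'-D\sim_\QQ\lambda c_jH$, the subvariety $Z$ has cost at most $\tau+c_j$.
\end{proof}

\section{Sublinear Bounds for Birationality} \label{Sec:Main}

In this section, $X$ is again a projective manifold of dimension $n\geq1$ with generically large fundamental group.

\subsection{The Cost of a Point} \hfill

Throughout this subsection, we assume that the following data are given:
\begin{quotation}
\itshape a birational morphism $f:X\to Y$ to a normal projective variety, a $\QQ$-divisor $\Delta\geq0$ on $Y$ such that $H=K_Y+\Delta$ is $\QQ$-Cartier and ample, and a nef and big line bundle $M$ on $X$ such that $2f^*H-M\sim_\QQ G$ for some $G\geq0$. \hfill\upshape($\star$)
\end{quotation}
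Choose a $\QQ$-divisor $G'\geq0$ such that $M-G'$ is ample. Let $\Sigma\subset Y$ be a thin set containing the singular locus, $\supp\Delta$, and the images of $\Sigma_X$, $\supp(G+G')$ and the exceptional locus of $f$.

\begin{lemma} \label{Lemma:Degree}
Let $W\not\subset\Sigma$ be a subvariety of dimension $r\geq1$ and cost at most $\tau$. Then
\begin{equation*}
H^r\cdot W\geq2^{-r} \quad\text{and}\quad H^r\cdot W\geq r!\,(\tau+3)^{-r}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $U$ be a sufficiently high resolution of the strict transform of $W$ in $X$. Let $H_U$ and $M_U$ be the pull-backs of $H$ and $M$. Then $M_U$ is a nef and big line bundle, and $2H_U-M_U$ is $\QQ$-linearly equivalent to an effective divisor. Hence $2^rH^r\cdot W\geq M_U^r\geq1$.

Let $D$ be as in Definition \ref{Def:Cost}. Applying Theorem \ref{Thm:Subadj} to $(Y,\Delta+D)$, we find an effective divisor $F$ on $U$, exceptional over $W^\nu$, such that $(1+\tau)H_U+F-K_U$ is pseudo-effective. If $W=Y$, the same holds because $\Delta\geq0$. Therefore
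\begin{equation*}
\vol(K_U+M_U)\leq\vol((\tau+3)H_U+F)=(\tau+3)^r\,H^r\cdot W.
\end{equation*}
Since $U$ has generically large fundamental group, the left hand side is at least $r!$ by Theorem \ref{Thm:Volume}.
\end{proof}

\begin{proposition} \label{Prop:Point}
There is a rational number $0<\tau<16\,n^{2/3}-3$ with the following property: for every $x$ in a dense Zariski open subset of $X$, there exists an effective $D_x\sim_\QQ\tau f^*H$ such that $x$ is an isolated point of the non-klt locus of $(X,D_x)$.
\end{proposition}

\begin{proof}
Let $\Sigma'\supset\Sigma$ be an arbitrary thin set, and put $R=2.85\,n^{2/3}$. We apply Theorem \ref{MainThm:Cut} repeatedly, always at points outside $\Sigma'$, so that Lemma \ref{Lemma:Degree} holds for each center. At every stage, we have a subvariety $W$ of dimension $r$ and cost at most $t-3$. Initially, $W=Y$, $r=n$ and $t=3$.

\smallskip
{\itshape\underline{Step 1.}} Suppose that $r>R$. Define a nondecreasing function on $(0,1]$ by
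\begin{equation*}
\phi(s)=\max\{1-s,\tfrac16\}^{-2}-1.
\end{equation*}
A primitive of $\log(v^{-2}-1)$ on $(0,1)$ is $v\log(v^{-2}-1)+\log\frac{1+v}{1-v}$, which tends to $\log4$ as $v\to1$. Hence
\begin{equation*}
\int_0^1\log\phi(s)\,ds=\log4-\log\tfrac75=\log\tfrac{20}{7}>1.
\end{equation*}
Take $c_j=t\,\phi(j/r)$. By Lemma \ref{Lemma:Degree} and the monotonicity of $\phi$,
\begin{equation*}
c_1\cdots c_r\,(H^r\cdot W)\geq r!\prod\nolimits_{j=1}^r\phi(j/r)>r!\,e^r>r^r.
\end{equation*}
Theorem \ref{MainThm:Cut} gives a subvariety of dimension $r'=r-j$ and cost at most $t'-3$, where
\begin{equation*}
t'=t+c_j=\frac{t\,r^2}{\max\{r',r/6\}^2}.
\end{equation*}
In particular, $t'r'^2\leq tr^2$, so the inequality $tr^2\leq3n^2$ is preserved. We repeat until the dimension is at most $R$. At that moment,
\begin{equation} \label{Eq:Middle}
t\leq\frac{3n^2}{\rho^2}, \quad\text{where}\quad \rho:=\max\{r,R/6\}\in[R/6,R].
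\end{equation}
If $n\leq R$, no cut is made, and \eqref{Eq:Middle} holds with $\rho=n$.

\smallskip
{\itshape\underline{Step 2.}} From now on, we take $c_j=2ej$. By Lemma \ref{Lemma:Degree},
\begin{equation*}
c_1\cdots c_r\,(H^r\cdot W)\geq e^rr!>r^r.
\end{equation*}
So each cut costs at most $2e$ times the drop in dimension. We arrive at a point $x\notin\Sigma'$ of cost at most $3n^2\rho^{-2}+2e\rho-3$. The function $3n^2\rho^{-2}+2e\rho$ is convex in $\rho$, and its values at $R/6$ and $R$ are
\begin{equation*}
\Big(\frac{3}{0.475^2}+0.95\,e\Big)n^{2/3} \quad\text{and}\quad \Big(\frac{3}{2.85^2}+5.7\,e\Big)n^{2/3}.
\end{equation*}
Both are less than $15.9\,n^{2/3}$.

\smallskip
{\itshape\underline{Step 3.}} Fix a rational $\tau$ with $15.9\,n^{2/3}<\tau+3<16\,n^{2/3}$. Let $D$ be a divisor obtained in Step 2, so that $(Y,D)$ is lc at $x$ and $\{x\}$ is an lc center. Let $T$ be the average of many general members through $x$ of a very ample system $|kH|$. For rational $0<\eps\ll\delta\ll1$, the divisor $(1-\eps)D+\delta T$ is non-klt at $x$ and klt on a punctured neighborhood. Adding an effective divisor that misses $x$, we make it $\QQ$-linearly equivalent to $\tau H$.

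For each $k$ such that $k\tau H$ is Cartier, consider the pairs $(x,T')\in Y_{\mathrm{reg}}\times|k\tau H|$ such that $x$ is an isolated non-klt point of $(Y,\frac1kT')$. They form a constructible set, since the parameter space has a finite stratification over whose strata there are simultaneous log resolutions. Let $Y_k\subset Y$ be the projection of this set. As $\Sigma'$ was arbitrary, $\bigcup_kY_k$ is not contained in any thin set. So some $Y_k$ is Zariski dense, and it contains a dense open set. Pulling back by $f$ completes the proof.
\end{proof}

\subsection{Separation of Points by Poincar\'e Series} \hfill

Poincar\'e series of products of $L^2$ sections were used by Gromov \cite{Gr} and Koll\'ar \cite{Ko95}. In our situation, the series will have at most one nonzero term at each of the two points to be separated.

\begin{proposition} \label{Prop:Bir}
Let $A$ and $B$ be line bundles and let $P$ be a $\QQ$-divisor on $X$, with $A-P$ and $B$ big. Suppose that every point $x$ of a dense Zariski open set $X_0$ is an isolated non-klt point of some effective $D_x\sim_\QQ P$. Then $|3K_X+2A+B|$ defines a birational map.
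\end{proposition}

\begin{proof}
Write $A-P\sim_\QQ A'+E$ with $A'$ ample and $E\geq0$. Put $X_1=X_0\setminus(\supp E\cup\Sigma_B)$, where $\Sigma_B$ comes from Proposition \ref{Prop:Jets}. Let $x\in X_1$ and $p\in\pi^{-1}(x)$. We apply Lemma \ref{Lemma:Ext} with $S=\{p\}$ and the pull-back of the metric $h_{A'}h_Eh_{D_x}$. This gives $f_p\in\calH(K_X+A)$ that is nonzero at $p$ and vanishes at all other points of $\pi^{-1}(x)$.

For $f,f'\in\calH(K_X+A)$ and $g\in\calH(K_X+B)$, the product $ff'g$ is integrable. So the series $\Theta(ff'g)=\sum_\gamma\gamma\cdot(ff'g)$ converges locally uniformly and defines a section of $3K_X+2A+B$ on $X$. Its value at $x$ is the sum of the values of $ff'g$ on $\pi^{-1}(x)$. By Proposition \ref{Prop:Jets}, we can choose $g$ with $g(p)\neq0$. Then $\Theta(f_p^2g)(x)\neq0$, so there are no base points in $X_1$.

Let $y\in X_1$ with $y\neq x$. If $f_p$ vanishes on $\pi^{-1}(y)$, then $\Theta(f_p^2g)$ vanishes at $y$ but not at $x$. Otherwise, choose $q\in\pi^{-1}(y)$ with $f_p(q)\neq0$. By Proposition \ref{Prop:Jets}, there exists $g'\in\calH(K_X+B)$ with $g'(p)=0$ and $g'(q)\neq0$. Then
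\begin{equation*}
\Theta(f_pf_qg')(x)=(f_pf_qg')(p)=0, \qquad \Theta(f_pf_qg')(y)=(f_pf_qg')(q)\neq0.
\end{equation*}
Thus the rational map is injective on the complement of a thin set, and it is birational onto its image.
\end{proof}

\subsection{Proofs of the Main Theorems} \hfill

In both theorems, we may replace $X$ by a higher smooth birational model, and $L$ by its pull-back. This changes neither the hypotheses nor the spaces of sections.

\begin{proof}[The proof of Theorem \ref{MainThm:Can}]
By Theorem \ref{Thm:Volume} with $L=K_X$, we may assume that $2K_X\sim M+F$, where $M$ is a nef and big line bundle and $F\geq0$. By \cite{BCHM}, $X$ has a canonical model $Y$. We may assume that $f:X\to Y$ is a morphism. Then $H=K_Y$ is ample and $K_X=f^*H+E$, where $E\geq0$ is $f$-exceptional.

The divisor $G=F-2E\sim_\QQ2f^*H-M$ has effective push-forward, and $-G$ is $f$-nef. By the negativity lemma, $G\geq0$. So ($\star$) holds with $\Delta=0$.

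Take $\tau$ from Proposition \ref{Prop:Point}, and put $a=\lfloor\tau\rfloor+1$. Then $aK_X-\tau f^*H=(a-\tau)K_X+\tau E$ is big. If $m\geq32\,n^{2/3}$, then $m>2\tau+6\geq2a+4$. The theorem follows from Proposition \ref{Prop:Bir} with
\begin{equation*}
P=\tau f^*H, \quad A=aK_X \quad\text{and}\quad B=(m-2a-3)K_X. \qedhere
\end{equation*}
\end{proof}

\begin{proof}[The proof of Theorem \ref{MainThm:Adj}]
Put $N=K_X+L$. By Theorem \ref{Thm:Volume}, we may assume that $N-M$ is effective for some nef and big line bundle $M$. By the same theorem, $K_X+M$ is big. Choose a klt boundary that is $\QQ$-linearly equivalent to $M$. Let $(Y,\Delta)$ be the log canonical model of the resulting pair \cite{BCHM}, and put $H=K_Y+\Delta$. On a higher model, we have a birational morphism $f:X\to Y$ and
\begin{equation*}
K_X+M\sim_\QQ f^*H+E,
\end{equation*}
where $E\geq0$ is $f$-exceptional.

Since no rational curve passes through a very general point of $X$, the divisor $K_X$ is pseudo-effective \cite{BDPP}. Hence $2K_X+M\sim_\QQ F$ for some $F\geq0$. Then $2f^*H-M\sim_\QQ F-2E$, which is effective by the negativity lemma. So ($\star$) holds. Moreover, $2N-f^*H\sim_\QQ(N-M)+L+E$ is big.

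Take $\tau$ from Proposition \ref{Prop:Point}, and put $a=\lceil2\tau\rceil+1$. If $m\geq64\,n^{2/3}$, then $m\geq2a+1$. Let $P=\tau f^*H$, $A=aN-K_X$ and $B=(m-2a)N-K_X$. The divisors
\begin{equation*}
A-P=L+(a-1-2\tau)N+\tau(2N-f^*H) \quad\text{and}\quad B=L+(m-2a-1)N
\end{equation*}
are big, and $3K_X+2A+B=mN$. Proposition \ref{Prop:Bir} completes the proof.
\end{proof}

\begin{remark}
If Step 1 in the proof of Proposition \ref{Prop:Point} is omitted, a point is reached at cost at most $2en<5.5\,n$. So the conclusion of Theorem \ref{MainThm:Can} also holds for $m\geq11n+6$, which is the better bound in small dimensions.
\end{remark}

\end{document}
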